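\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\bM}{\mathsf{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{A full II$_1$ factor without free subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a II$_1$ factor with separable predual which does not have property $\Gamma$ and contains no copy of the free group factor $L(\F_2)$. This answers in the negative Popa's version of the von Neumann problem for factors without property $\Gamma$. In particular, no diffuse subalgebra of this factor can be enlarged by adjoining a free element. The trace is defined by a sum over planar diagrams, and the main tool is a graded small cancellation method in which random tensors replace group relators.
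\end{abstract}

\maketitle

Jiang and Skalski \cite{JS} began the study of maximal subgroups and subalgebras with the Haagerup property. A basic way to show that a Haagerup subgroup is not maximal, used in \cite[Section 2]{JS}, is to adjoin a free element. The most extreme examples come from groups in which this is impossible: as recorded in \cite[Section 5]{JS}, $\mathbb Z$ is a maximal Haagerup subgroup in Olshanskii's torsion-free Kazhdan monsters \cite{Ol}. The von Neumann algebraic results of \cite{JS} concern inclusions whose intermediate algebras come from groups, actions or equivalence relations. To decide whether a factor can behave like a monster, one has to control \emph{all} its subalgebras. The first problem of this kind is Popa's question whether every non-amenable II$_1$ factor contains $L(\F_2)$; see \cite[Section 1]{JW} for its history.

The absence of free subgroups does not settle the matter. Gaboriau and Lyons \cite{GL} showed that $L(\mathbb Z\wr\Gamma)$ contains $L(\F_2)$ for every non-amenable $\Gamma$, and Berendschot and Vaes \cite{BV} showed that $L(\F_2)$ has a measure equivalence embedding into every non-amenable II$_1$ factor. Very recently B.~Jiang and Wu \cite{JW} proved that $L(\F_2)$ does not embed into the factor of Thompson's group $F$, which is non-amenable by \cite{OAI}. Their proof rests on commuting subgroups, and $L(F)$ is McDuff. As they point out, their example does not address Popa's questions for factors without property $\Gamma$ or with Property (T). We answer the first of these.

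\begin{thmA}
There is a II$_1$ factor $\bM$ with separable predual such that:
\begin{enumerate}
\item for some self-adjoint $s_1,\dots,s_{100}\in\bM$ we have $\|x-\tau(x)1\|_2^2\le\sum_i\|[s_i,x]\|_2^2$ for all $x\in\bM$, so that $\bM$ does not have property $\Gamma$;
\item no amplification of $\bM$ contains a copy of $L(\F_2)$.
\end{enumerate}
\end{thmA}

We do not obtain Property (T), and we do not exclude non-amenable Haagerup subalgebras in general.

The idea is the following. For free Haar unitaries $y$, Haagerup's inequality \cite{Ha} bounds the norm of a random normalised combination $\gamma(y)$ of words of length $m$ by a polynomial in $m$. We approximate $y$ by polynomials $x$ and alter the trace so that $\gamma(x)$ becomes exponentially large on a projection of tiny trace. One such alteration is useless, since $y$ may differ from $x$ on that projection. We make so many that the total trace of the projections exceeds the square root of the number of words. H\"older's inequality then forces large norms on $y$ as well. The work lies in keeping the trace positive, and in repeating the process for a dense set of $x$.

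The scheme of imposing longer and longer relations is Olshanskii's. Traces given by planar diagrams appear in \cite{GJS}. Cutting planar maps along extremal geodesics, and the notion of a tight face, are taken from \cite{BG,BGM}. The final spectral gap argument is modelled on \cite{Sn}.

Section 1 introduces the diagrams, and Section 2 contains the geometric facts about them. In Section 3 we choose the relations and prove positivity. Theorem A is proved in Section 4, and Section 5 lists some open problems.

Throughout, $C$ and $c$ denote positive absolute constants which may change from line to line. We write $\avg$ for the average over a finite set and $\mathbb E$ for Gaussian expectation. Inner products are linear in the first variable. We often use the consequences of Euler's formula that a simple planar graph on $k$ vertices has at most $3k$ edges, and at most $2k-4$ if it is bipartite and $k\geq3$.

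\section{Traces defined by planar diagrams -- general aspects}

\subsection*{Letters and diagrams}
Fix a small absolute constant $\eps>0$ and a large one, $A$. For each \emph{level} $n\ge1$ we shall choose integers $\ell_n$ and $K_n$, with $40\mid\ell_n$, such that
\begin{equation}\label{sizes}
\ell_n^A\le K_n^{\eps},\qquad K_n^2\le 200^{1.01\ell_n}.
\end{equation}
The number $\ell_n$ can be taken as large as we like in terms of the earlier levels. Let $\Omega_n$ be a set of $\lceil K_n^{2.1}\rceil$ \emph{labels} and put $\beta_n=K_n^{1.01}/|\Omega_n|$.

There are self-adjoint letters $s_1,\dots,s_{100}$ of level $0$ and length $1$. The letters of level $n$ are the symbols $[x,\omega,x']$ with $\omega\in\Omega_n$ and $x,x'\in\{u,v,o\}$. Such a letter has adjoint $[x',\omega,x]$ and length $|x|+|x'|$, where
\[|u|=|o|=0.55\,\ell_n,\qquad |v|=0.75\,\ell_n .\]
The free $*$-algebra on all the letters is $\bigoplus_jH_j$, where $H_j$ is spanned by the words of total length $j$. By \eqref{sizes} the sum of $200^{-\text{length}}$ over all letters is at most $1$, so $\dim H_j\le200^j$. A polynomial is \emph{plain} if it does not involve $o$; this symbol is needed only in Lemma \ref{L1}.

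For each $\omega\in\Omega_n$ we shall choose a plain polynomial $\zeta_\omega=\sum_w\zeta_\omega(w)w$ in letters of level less than $n$. Its words will have even lengths in $[(1-10^{-6})\ell_n,\ell_n]$.

\begin{defn}
A \emph{diagram} is a finite connected plane graph of the following kind. Each vertex is either \emph{ordinary} or a \emph{cone} of some level $n\geq1$. Each edge is either a unit edge between ordinary vertices, or a \emph{spoke} of type $u$, $v$ or $o$ between a cone and an ordinary vertex. A spoke has the level of its cone and the length given above. Each bounded face is a \emph{sector} of some level $n$: its boundary consists of a $u$-spoke and a $v$-spoke meeting at a cone of level $n$ (the \emph{apex}), and of a walk (the \emph{base}). The base has even length in $[(1-10^{-6})\ell_n,\ell_n]$ and uses only unit edges and $u$- or $v$-spokes of lower levels.

A diagram is \emph{tight} if every closed walk with odd winding number about a sector is at least as long as the perimeter of that sector.
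\end{defn}

All diagrams below are tight, are taken up to orientation preserving homeomorphism, and have a marked outer corner at an ordinary vertex. A \emph{labelling} assigns some $s_i$ to each unit edge and a label to each cone. A walk between ordinary vertices then reads a word.

The \emph{weight} of a labelled diagram is a product over its sectors and cones. Consider a sector of level $n$ with apex labelled $\omega$, whose base reads $w$ from the $u$-end to the $v$-end. If the sector lies to the left of this walk, we call it and its base \emph{positive}, and it contributes $K_n^\eps\zeta_\omega(w)$. Otherwise it is \emph{negative} and contributes the complex conjugate. So if faces are kept on the left, a positive base carries $K_n^\eps\zeta_\omega$ and a negative one carries $K_n^\eps\zeta_\omega^*$. A corner at a cone is \emph{open} if it is not the apex corner of a sector. A cone of level $n$ with $s$ open corners contributes $\beta_n^{1-s/2}$.

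Let $\tau(w)$ be the sum of the weights of the labelled diagrams whose boundary reads $w$ from the marked corner, with the outer face on the left. We write $\tau_n$ for the same functional when only levels at most $n$ are used. Only sectors of perimeter at most the length of $w$ can occur, and there are finitely many diagrams with given numbers $b_1,b_2,\dots$ of sectors of each level. In all sums over diagrams we sum over $b_1$ first, then over $b_2$, and so on. Proposition \ref{positive} will show that each of these series converges absolutely, so identities coming from weight preserving bijections hold by Cauchy multiplication.

Moving the marked corner and reflecting show that $\tau(ab)=\tau(ba)$ and $\tau(a^*)=\overline{\tau(a)}$. All closed walks have even length, so $\tau$ vanishes on words of odd length.

\subsection*{Cutting along geodesics}

\begin{lem}\label{glue}
Every base is a geodesic. If two diagrams are glued along a boundary path which is a geodesic in both, the result is tight and contains both isometrically.
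\end{lem}
\begin{proof}
A shortcut between two points of a base would express the boundary of its sector as the sum modulo $2$ of two closed walks, both shorter than the perimeter. One of them has odd winding number about the sector, contradicting tightness. For the second statement, replace each excursion of a walk into one piece by a segment of the common path. This does not increase the length or change winding numbers about the sectors of the other piece.
\end{proof}

A \emph{bigon} is a diagram whose boundary is divided into two geodesics. For words $a,b$, let $G(a,b)$ be the sum over bigons with boundary $b^*a$. It vanishes unless $a$ and $b$ have the same length; we write $G_j$ for the resulting Hermitian form on $H_j$. Let $Va=\sum_bv(a,b)b$, where $v(a,b)$ is the sum over diagrams with boundary $b^*a$ in which the part reading $b^*$ is the \emph{only} geodesic between its ends. Then $Va-a$ involves only shorter words, so $V$ has an inverse $W$. Note that on $H_{\le\ell_n}$ the objects $G,V,W$ depend only on the levels below $n$.

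\begin{prop}\label{wick}
The number $\tau(W\eta_1\cdots W\eta_p)$ is the sum over diagrams with $p$ geodesic boundary sides carrying $\eta_1,\dots,\eta_p$. In particular $\tau((W\eta)^*W\xi)=G(\xi,\eta)$. The same rule applies when only some factors have the form $W\eta$, and it applies to $V(W\eta_1\cdots W\eta_p)$.
\end{prop}
\begin{proof}
Among the geodesics joining the ends of a boundary arc there is one closest to that arc: if two of them cross, follow the outer one between consecutive meetings. Cutting along it removes a diagram counted by $V$. By Lemma \ref{glue} any such diagram can be glued back, and this creates no new geodesics between points of the other piece. Weights multiply, because gluing removes two open corners at each cone on the cut. Thus putting $a$ on an arc has the same effect as putting $Va$ on it and requiring it to be a geodesic. Treat the arcs one at a time.
\end{proof}

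Every bigon is uniquely a chain of single letters and \emph{clusters}. A cluster is a bigon which contains a sector and whose sides share no ordinary vertex apart from their ends.

\subsection*{Skeletons}
Suppose the boundary of a diagram is divided into \emph{sides}. Each is either required to be a geodesic, or is a single letter of positive level, called a \emph{loose letter}. Bases also count as geodesic sides.

Suppose two geodesic sides share at least two ordinary vertices, and take their segments between the first and the last of these. By tightness the segments do not enclose the faces to which the sides belong. So they bound a bigon, attached to the rest only at its ends. We call it a \emph{strip}. Two strips are nested or meet at most in their ends. By the proof of Lemma \ref{glue}, replacing a strip by another bigon of the same length preserves tightness and all distances outside it.

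The \emph{skeleton} is obtained by collapsing every maximal strip to an edge of the same length and forgetting the labels. For a cluster we do not count the whole cluster as a strip. Each side is now divided into \emph{legs}, namely its strips and its remaining letters. We write $r(S)$ for the number of legs of a side $S$, and $r(D)$ for their total number in a skeleton $D$.

The sum over the diagrams with a given skeleton is a tensor contraction. A strip leg of length $j$ carries the space $(H_j,G_j)$, and a letter leg of level $n$ carries $\ell^2(\Omega_n)$. The vector on a side is \emph{cut} into legs, that is, projected onto the words which split accordingly. The two legs of a strip are paired by $G(\xi,\eta^*)$. A cone makes the labels of its letters and sectors equal, and sums over this label with weight $\beta_n^{1-s/2}$. The sides and cones form a planar graph, whose edges come from strips, open corners and apexes.

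For a base $B$ of level $n$ write $K_B=K_n$ and $\ell_B=\ell_n$.

\begin{lem}\label{count}
Given an absolute constant $\kappa$, put $w(D)=\kappa^{r(D)}\prod_BK_B^{-\eps/2}$, the product being over all bases. If $A$ and $\ell_1$ are large enough, then:
\begin{enumerate}
\item the sum of $w(D)$ over skeletons with $p$ boundary sides $S$ of given lengths is at most $C^p\prod_S(2+|S|)^C$, and any two geodesic sides may be omitted from the product;
\item the sum of $j(D)w(D)$ over all skeletons of clusters is at most $1/100$, where $j(D)$ is the length of the cluster.
\end{enumerate}
\end{lem}
\begin{proof}
Let there be $b$ bases. The strips form a simple planar graph on the sides. A cone with no sector and no loose letter lies on at least three sides, so any $t\geq1$ such cones lie on at least $t/2+2$ sides. Hence the skeleton has at most $C(b+p)$ edges and legs. There are at most $C^{b+p}$ such plane graphs with their types of edges and corners \cite{Tu}.

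It remains to choose the levels of the sectors, the lengths of the strips and the levels of the cones just mentioned. A strip or cone offers at most as many choices as the length of any side meeting it. By the above sparsity, these choices can be charged to the sides not omitted, boundedly many to each. The only exception is a strip between the two omitted sides, whose length is determined by the rest. So the sum in (1) is at most
\[C^p\prod_S(2+|S|)^C\sum_{b\ge0}\Big(C\sum_n\ell_n^CK_n^{-\eps/2}\Big)^b .\]
In a cluster we have $b\ge1$ and every boundary letter borders a sector, so $j(D)\le\prod_BC\ell_B$. This gives (2).
\end{proof}

\section{Geometry of a single level}

Fix a level $n$ and a skeleton, viewed as a diagram by filling the strips with paths of unit edges. In this section lengths are measured in units of $\ell_n$. Points are \emph{near} if their distance is at most $10^{-6}$. Unless stated otherwise, bases, cones and spokes have level $n$. The boundary sides and the bases of higher levels are called \emph{outer sides}. We allow those bases to be subdivided into sides in the same way as the boundary.

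A closed walk of length less than $2.299$ is called \emph{short}. It has even winding number about the outer face and all sectors of level at least $n$. These are the only faces bordering a spoke, so
\begin{equation}\label{star}
\text{a short closed walk traverses each spoke an even number of times.}
\end{equation}

Suppose we are given a system of \emph{contacts}. Each contact joins some legs of two geodesic sides, which are bases or outer sides. It is either a strip, or is carried by a connected set of bases and cones of lower levels, all points of its legs being near each other. The carrying sets are pairwise disjoint, so the contacts can be drawn as disjoint arcs. For a base $B$ and another side $S$, let $f(B,S)$ be the length of the longest interval in $B$ whose interior meets no leg in contact with $S$.

\begin{lem}\label{fold}
Let $B$ have apex $z$. If $S$ is another base with apex $z$, or a geodesic side through $z$, then $f(B,S)\ge0.395$.
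\end{lem}
\begin{proof}
Suppose a point of $B$ within $0.595$ of its $u$-end is near $S$. Walk to it from $z$ by the $u$-spoke and cross to $S$. Return to $z$ along $S$, or the shorter way round the sector of $S$. This walk has length at most $1.145+1.15+10^{-5}$. By \eqref{star} the $u$-spoke of $B$ belongs to $S$ or to its sector. The same holds for the $v$-spoke if a point within $0.395$ of the $v$-end is near $S$.

These cannot both happen. A geodesic cannot contain both spokes, as $B$ is shorter. If another sector had both spokes, the two bases would form a short closed walk with odd winding number about the sector of $B$.
\end{proof}

\begin{lem}\label{stars}
\begin{enumerate}
\item A cone with no open corner has an even number of sectors, at least four. If it has four, with bases $B_1,\dots,B_4$ in cyclic order, then $f(B_1,B_2)+f(B_3,B_4)\ge1.14$.
\item A cone whose only open corner lies on a geodesic side $S$ has at least two sectors. If it has two, then $f(B_1,B_2)\ge0.54$ and $f(B_1,S)+f(B_2,S)\ge1.14$.
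\end{enumerate}
\end{lem}
\begin{proof}
Spoke types alternate between adjacent sectors. The lower bounds on the number of sectors follow from the previous proof and the fact that a geodesic does not backtrack.

(1) The four bases form a closed walk with odd winding number about each of the four sectors. Starting from the common end of $B_1$ and $B_2$, take the last point of $B_1$ near $B_2$ and make a shortcut there. Do the same for $B_3$ and $B_4$. The discarded loops are short, so the new walk still has odd winding number. As bases are geodesics, its length is at most $2f(B_1,B_2)+2f(B_3,B_4)+10^{-5}$. It must be at least $2.299$.

(2) The same shortcut gives a path of length at most $2f(B_1,B_2)+10^{-5}$ between the ends of a letter of $S$. That letter has length at least $1.1$. Next, starting from the end of $B_i$ on that letter, take the last point of $B_i$ near $S$. The remaining parts of the two bases have total length $e\le f(B_1,S)+f(B_2,S)$. Close them up along $S$. The resulting walk has length at most $2e+10^{-5}$, and it differs modulo $2$ from the sum of the two sector boundaries by two short loops. So it is not short.
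\end{proof}

Call a base $B$ \emph{bad} if $f(B,S)<0.004$ for some $S$ which is an outer side or a base of the opposite sign. We call such an $S$ a \emph{partner} of $B$. Otherwise $B$ is \emph{good}.

\begin{lem}\label{bad}
Let $B$ be a bad base with apex $z$ and partner $S$.
\begin{enumerate}
\item If $S$ is an outer side, it does not pass through $z$, and it is a partner of at most two bases at $z$.
\item If $S$ is a base with apex $z'$, then $0<d(z,z')\le1.12$. At most two bases at $z$ have partners at $z'$, and at most one geodesic side passes through both $z$ and $z'$.
\end{enumerate}
\end{lem}
\begin{proof}
Lemma \ref{fold} shows that $z\notin S$ in (1) and $z\ne z'$ in (2).

In (1) the $u$-end of $B$ is within $0.005$ of $S$. Two such bases give a short closed walk through their $u$-spokes, returning along $S$. By \eqref{star} these spokes coincide, and a spoke borders only two faces.

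In (2), take contact points within $0.004$ of the two ends and the midpoint of $B$. The corresponding points of $S$ have the same mutual distances up to $10^{-5}$, so they occur in the same or the reverse order. The contacts are disjoint arcs and the signs are opposite, so by planarity the cyclic order is preserved when both bases are read from their $u$-ends. Hence the order is the same, and the two $u$-ends are within $0.02$ of each other. This gives a path from $z$ to $z'$ of length at most $1.12$, starting with the $u$-spoke of $B$. By \eqref{star} every path from $z$ to $z'$ of length at most $1.12$ uses this spoke. It borders the sector of $B$ on one side, and both remaining claims follow.
\end{proof}

\section{Construction of the levels}

A \emph{link} is a linear form on some legs of one side, or a bilinear form between some legs of one side and some legs of another, of norm at most one. Strips are links. We use the following fact repeatedly:
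\begin{equation}\label{CS}
\text{a complete contraction of vectors by links is bounded by the product of their norms.}
\end{equation}
Indeed, one absorbs each link into one of its vectors and applies the Cauchy--Schwarz inequality.

Consider a skeleton $D$ with $p$ outer sides relative to level $n$. Put $p'=0$ if there are exactly two, both geodesic, and $p'=p$ otherwise. Contracting all bases and cones of level at most $n$ gives a form $T_n(D)$ on legs of the outer sides. Put $C_n=\exp(\ell_n^6)$ and $C_0=1$. We shall choose the levels so that the next two statements hold for every $n$.

\begin{prop}\label{links}
There is a finite list of links such that, whatever the later levels are, every $T_n(D)$ is a linear combination of tensor products of links from the list, the absolute values of the coefficients summing to at most
\[C_n^{p'}\prod_{B\text{ of level}\le n}4^{r(B)}K_B^{-\eps}.\]
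In each product, the legs of every link lie in a set of diameter at most $C_n$. The two-sided links join geodesic sides and are carried by disjoint connected sets of bases and cones of level at most $n$.
\end{prop}

For $0<i<j$, sort the words of length $j$ according to whether position $i$ lies between two letters, or inside a letter occupying an interval $[a,b]$. This defines the form
\[\Delta_{j,i}=(G_i\otimes G_{j-i})\oplus\bigoplus_{a<i<b}G_a\otimes1\otimes G_{j-b}\]
on $H_j$, where $1$ makes the letters orthonormal.

\begin{prop}\label{positive}
The summations over $b_1,\dots,b_n$ converge absolutely, one after another. If only levels at most $n$ are used, the forms $G_j$ are positive definite and
\begin{equation}\label{gram}
\tfrac12\Delta_{j,i}\le G_j\le2\Delta_{j,i}.
\end{equation}
Thus $\tau_n$ is a tracial state. The norm in its GNS representation satisfies
\begin{equation}\label{RD}
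\|a\|_{(n)}\le C_n^3(2+j)^C\|a\|_2\qquad(a\in H_{\le j}).
\end{equation}
\end{prop}

By \eqref{gram}, cutting into $r$ pieces and concatenating $r$ pieces are maps of norm at most $2^r$. For $n=0$ both propositions are elementary, $\tau_0$ being the law of free semicircular elements. From now on we assume them for $n-1$ and construct level $n$, dropping its index. Norms on $H_j$ are those given by $G$.

\subsection*{The vectors $\zeta_\omega$}
Let $\cS$ consist of a basis of a free group together with its inverses. Its cardinality is a large absolute constant, chosen after $\eps$. For $a\in\cS^{m}$ let $a^{-1}\in\cS^{m}$ be the formal inverse. Put $q=1000$.

A \emph{seed} is a family $(X_a)_{a\in\cS^{m_0}}$ of plain polynomials in $H_{\le j}$ with coefficients in $\mathbb Q(i)$, which are all even or all odd, such that $|\cS|^{m_0}\le200^{1.01j}$. For $w=a_1\cdots a_{2t}\in\cS^{2tm_0}$ put
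\[X_w=X_{a_1}X_{a_2^{-1}}^*X_{a_3}X_{a_4^{-1}}^*\cdots X_{a_{2t}^{-1}}^* .\]
Each level treats one seed whose letters have lower levels. By the usual bookkeeping, every seed is treated at infinitely many levels.

Given the seed, take a large multiple $r$ of $40q$ and put
\[m=rm_0,\qquad \ell=rj,\qquad K=|\cS|^{m/2},\qquad k=|\cS|^{m/q}=K^{2/q}.\]
Since $|\cS|$ is large, $m\le10^{-7}\ell$. We take $r$ so large that \eqref{sizes} holds, $\ell^A\le e^m$, and both $C_{n-1}$ and the size of the list at level $n-1$ are at most $\log m$. If $\|X_w\|_2>1$ for some $w\in\cS^{m/q}$, we replace the seed by zero. In this subsection all words are plain.

\begin{lem}\label{concat}
For even $\eta_1,\dots,\eta_q\in H_{\le\ell/q}$, the part of $V(W\eta_1\cdots W\eta_q)$ of length at least $\ell-m$ equals
\[e^{Cm}\sum_\sigma p_\sigma\,(A^\sigma_1\eta_1)\cdots(A^\sigma_q\eta_q).\]
Here $(p_\sigma)$ is a probability vector and the $A_i^\sigma\colon H_{\le\ell/q}\to H_{j_i}$ are contractions, all independent of the $\eta_i$. The lengths $j_i=j_i(\sigma)$ satisfy $|j_1+\dots+j_i-i\ell/q|\le3m$, and their sum is even and lies in $[\ell-m,\ell]$.
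\end{lem}
\begin{proof}
Fix the lengths of the $q$ inputs and of the output. We sum over skeletons in which the output side is the only geodesic between its ends. Strips along that side are then trivial. So the output is the concatenation of the vector, on the output legs, that represents the usual contraction. By Proposition \ref{links} for $n-1$ and Lemma \ref{count}, we may fix the skeleton and one product of links, at total cost $e^{Cm}$.

Parametrise the concatenated inputs and the output by length from their common starting point. The output is a geodesic, and is at most $m$ shorter than the inputs. Hence the junctions of the inputs are within $m$ of the numbers $i\ell/q$. For the same reason, points matched by a strip or joined by a link from the list have parameters differing by at most $m+C_{n-1}$. We can therefore split the output, between legs and within $3m$ of the numbers $i\ell/q$, into $q$ intervals.

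Call a link or strip misplaced unless all its legs lie on the $i$th input and the $i$th output interval, for a single $i$. The legs of misplaced ones have parameters within $10m$ of the numbers $i\ell/q$. Since $\dim H_j\le200^j$, expanding them in orthonormal bases costs $e^{Cm}$. What remains is a product of $q$ maps of the required form.
\end{proof}

For each $\sigma$ and $i$, the covariance operator of the family $(A_i^\sigma VX_w)_{w\in\cS^{m/q}}$ has trace at most one. (By this we mean the average of the associated rank one positive operators.) Let $\Pi_i^\sigma$ be its spectral projection for $[0,k^{-0.999}]$, so that $1-\Pi_i^\sigma$ has rank at most $k^{0.999}$. For $w=w_1\cdots w_q\in\cS^m$ put
\[\xi_w^\sigma=(\Pi_1^\sigma A_1^\sigma VX_{w_1})\cdots(\Pi_q^\sigma A_q^\sigma VX_{w_q}),\qquad \xi_w=\sum_\sigma p_\sigma\xi^\sigma_w .\]
We call the $q$ factors \emph{blocks}. The covariance $\varrho_i^\sigma$ of a block has trace at most one and Hilbert--Schmidt norm at most $K^{-0.999/q}$. Finally take independent standard complex Gaussians $g_{\omega,\sigma,w}$ and put
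\[\zeta_\omega=K^{-1}\sum_{\sigma,w}\sqrt{p_\sigma}\,g_{\omega,\sigma,w}\,\xi^\sigma_w,\qquad
\gamma_{\omega,w}=K^{-1}\sum_\sigma\sqrt{p_\sigma}\,g_{\omega,\sigma,w}.\]
Then $\mathbb E\,\overline{\gamma_{\omega,w}}\zeta_\omega=K^{-2}\xi_w$. Everything asserted in the rest of this section holds with probability tending to one as $r\to\infty$, and in the end we fix one such outcome. To begin with, $\|\zeta_\omega\|,\|\gamma_\omega\|_2\le\ell$ for all $\omega$, because $|\Omega|\le e^{C\ell}$.

\subsection*{Gaussian networks}
A \emph{closed network} consists of $b\geq1$ bases, each carrying $\zeta_\omega$ or $\zeta_\omega^*$ cut into legs, and possibly some deterministic unit vectors. All legs are contracted by deterministic links. The bases are partitioned into \emph{stars}. Those of one star have a common label, which is either prescribed or summed over $\Omega$ with weight $\beta$. Define $f(B,B')$ as in Section 2, with the links as contacts. Here a base $B$ is good if $f(B,B')\ge0.004$ for all bases $B'$ of the opposite sign. A star is \emph{admissible} if every partition of it into pairs of opposite signs has $\sum(f(B,B')-0.003)\ge1.06$.

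\begin{lem}\label{gauss}
Suppose a closed network has $g$ good bases and $a$ summed stars, all of them admissible. Let $F$ be its value divided by $\prod_B4^{r(B)}$. Then $(\mathbb E|F|^2)^{1/2}\le(Cb)^bK^{-c(a+g)}$.
\end{lem}
\begin{proof}
Apply Wick's formula to the union of the network and its conjugate. There are at most $b!$ pairings; fix one. Regard each pair $B,B'$, with the links between $B$ and $B'$ contracted, as one vector. We claim that its norm is at most
\begin{equation}\label{pair}
C\,4^{r(B)+r(B')}K^{-0.999\max(0,\,f(B,B')-0.003)}.
\end{equation}
Fix $\sigma$. At least $q(f(B,B')-0.003)$ blocks of $B$ meet no leg in contact with $B'$. Diagonalise the tensor product of their covariances, with eigenvalues $\lambda_\alpha$ and orthonormal eigenvectors $e_\alpha$. Up to cutting and concatenation, our vector is $\sum_\alpha\lambda_\alpha e_\alpha\otimes t_\alpha$, where each $t_\alpha$ is an average of contractions of two vectors of norm at most one. Its norm is at most $(\sum\lambda_\alpha^2)^{1/2}$. Cutting and concatenation cost $4^{r(B)+q}$ for each base $B$, and \eqref{pair} follows.

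By \eqref{CS} the pairing is bounded by the product of these norms and the label sums. A label sum is $K^{1.01}$ times an average. A summed star paired within itself gains $K^{-1.05}$ from \eqref{pair}. If $t$ summed stars are not paired within themselves, each must share its label with another star. This has probability at most $|\Omega|^{-t/2}\le K^{-1.05t}$. So, apart from a factor $C^b$, the normalised pairing is at most $(K^{-0.04a})^2$. Using only the good bases, it is at most $(K^{1.01a-0.0004g})^2$. Take the geometric mean, with weight $10^{-4}$ on the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{links}]
Let $D$ have $b$ bases of level $n$. If $b=p'=0$, then $T_n(D)=T_{n-1}(D)$. Otherwise apply the proposition for $n-1$, at cost $C_{n-1}^{p+b}$, and fix one product of links. Its two-sided links and the strips form a system of contacts as in Section 2. From now on bases and cones have level $n$.

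\emph{Step 1: cutting into small pieces.}
Consider the planar graph of bases and cones, with edges given by contacts and apexes. We delete a set $\Sigma$ of its vertices. First delete the cones which carry a loose letter or at least three open corners. There are at most $3p'$ of these, and every other cone has a sector. Next, by the planar separator theorem \cite{LT}, delete at most $Cb/\ell^2$ vertices so that all components have at most $\ell^4$ vertices. Delete also the apexes of the deleted bases. Finally delete the components adjacent to three or more outer sides, of which there are at most $2p'$. Thus
\[|\Sigma|\le Cb/\ell^2+Cp'\ell^4 .\]
Fix the labels of the deleted cones, and expand the deleted bases in orthonormal bases of their legs. The deleted cones have at most $2(|\Sigma|+p')$ open corners, so this costs $\exp(C\ell(|\Sigma|+p'))$. Each remaining component $X$ defines an operator $T_X$ between legs of at most two outer sides. After normalisation, these operators and the leftover old links and basis vectors are the new links. They range over a finite list and have the stated geometric properties.

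\emph{Step 2: the norm of a piece.}
Let $X$ contain $b_X$ bases, $g_X$ good bases, and $a_X$ cones with at most one open corner. We claim that
\begin{equation}\label{piece}
\|T_X\|\le(\ell^CK^\eps)^{b_X}K^{-c(a_X+g_X)}\prod_{B\in X}4^{r(B)}.
\end{equation}
The operator is block diagonal in the labels of the cones with two open corners, so we fix these labels. The links from $X$ to outer sides are contractions composed with the rest, so we may drop them. Call the remaining operator $T$.

Apart from the factors $K^\eps$, the number $\Tr(T^*T)^2\geq\|T\|^4$ is a closed network formed by four alternately reflected copies of $X$. A base is joined to its mirror image exactly along the legs which were in contact with the relevant outer side. Hence good bases remain good. A cone with no open corner gives four summed stars. A cone with one open corner has weight $\beta^{1/2}$, and gives two summed stars, each consisting of its bases and their mirror images. All these stars are admissible: this follows from Lemma \ref{fold} if there are at least three pairs, and from Lemma \ref{stars} if there are two. (A pair without contacts has $f>0.99$.) So Lemma \ref{gauss} applies.

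There are at most $\exp(b_X\ell^2)$ possible networks with a given $b_X\le\ell^4$, counting links, basis vectors and prescribed labels. Each value is a polynomial of degree $4b_X$ in Gaussians, so its $L^{\ell^2}$-norm is at most $\ell^{4b_X}$ times its $L^2$-norm \cite[Chapter 5]{Ja}. Markov's inequality and a union bound give \eqref{piece} for all of them simultaneously.

\emph{Step 3: counting.}
Put $a=\sum a_X$ and $g=\sum g_X$, and let $t$ be the number of undeleted cones with two open corners. By Lemma \ref{bad} and planarity, there are at most $C(a+t+|\Sigma|+p')$ bad bases.

Consider one of the $t$ cones, $z$, which has no good base. It lies on both outer sides of its component. By Lemma \ref{bad}, a base at $z$ has a partner with apex $z'\neq z$, where $d(z,z')\le1.12\ell$ and $z'$ does not lie on both of these sides. So $z'$ is deleted or has at most one open corner. Assign to $z$ such a $z'$ and one side $S$ through $z$. The pairs $(z',S)$ form a planar bipartite graph. Each pair occurs at most three times, since cones on a geodesic are at least $1.1\ell$ apart. Hence $t\le g+C(a+|\Sigma|+p')$, and so
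\[b\le C(a+g+|\Sigma|+p').\]
Multiply the bounds \eqref{piece} and the costs of the expansions, using $\log K\le C\ell$. Apart from the factors $4^{r(B)}$, the result is at most $\exp(Cp'\ell^5)(\ell^CK^{\eps-c})^b$. This is at most $C_n^{p'}K^{-\eps b}$ if $\eps$ is small and $A$ is large.
\end{proof}

\subsection*{Convergence and positivity}

\begin{proof}[Proof of Proposition \ref{positive}]
Fix the numbers of sectors of levels above $n$ and the words on their bases. Regard each letter of these bases and of the boundary as a separate side, geodesic if it has level $0$ and loose otherwise. All strips then have length at most $\ell$, so they contain only sectors of level below $n$. Refilling them does not affect any condition in our sums. By induction, for fixed $b_n$ the sum over $b_1,\dots,b_{n-1}$ is an absolutely convergent sum over the analogous skeletons for $n-1$. It can therefore be regrouped according to the present skeletons. By Proposition \ref{links} and Lemma \ref{count}, the sum over the present skeletons converges absolutely even when $b_n$ varies. This proves the first claim, and also justifies regrouping according to coarser divisions into sides.

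We prove \eqref{gram} by induction on $j$, starting from $G_0=1$ and $G_1=1$. Let $E_j$ be the part of $G_j$ coming from single clusters. The strips in a cluster are shorter than $j$. So by \eqref{gram} for smaller lengths, cutting one of its boundary sides into $r$ legs has norm at most $C^r$ on $(H_j,\Delta_{j,i})$. Proposition \ref{links} with $p'=0$ and Lemma \ref{count}(2) give
\[-\theta_j\Delta_{j,i}\le E_j\le\theta_j\Delta_{j,i},\qquad\text{where }\sum_jj\theta_j\le\tfrac1{100}.\]
The decomposition of bigons into chains shows that
\[G_j-\Delta_{j,i}=\sum_{a<i<b}G_a\otimes E_{b-a}\otimes G_{j-b}.\]
By induction $G_a\otimes\Delta_{b-a,i-a}\otimes G_{j-b}\le4\Delta_{j,i}$. So the difference lies between $\pm0.04\,\Delta_{j,i}$, which proves \eqref{gram}. Positivity of $\tau_n$ follows from Proposition \ref{wick}.

A matrix coefficient of $W\eta$, with $\eta\in H_j$, between $WH_i$ and $WH_{i'}$ is a sum over diagrams with three geodesic sides. It vanishes unless $|i-i'|\le j$. Now \eqref{RD} follows from Proposition \ref{links}, \eqref{CS} and Lemma \ref{count}(1), omitting the sides of lengths $i$ and $i'$.
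\end{proof}

\subsection*{Further estimates}
Put
\[e_\omega=[u,\omega,v],\qquad \nu_\omega=e_\omega-\beta^{1/2}K^\eps W\zeta_\omega .\]
Splitting $w\in\cS^m$ into two halves turns $\gamma_\omega$ into a $K\times K$ matrix. Define the matrix of polynomials
\[Z=\beta^{1/2}\sum_\omega\overline{\gamma_\omega}\otimes\nu_\omega .\]

\begin{prop}\label{further}
The following hold with probability tending to one.
\begin{enumerate}
\item $\|x\|_{(n)}\le\ell^C\|x\|_2$ for all $x$ in a prescribed set of at most $\exp(\ell^2)$ elements of $H_{\le\ell}$.
\item The norm of $Z$ in $L^{2000}(\Tr\otimes\tau_n)$ is at most $K^{0.007}$.
\item $\sum_w\|\avg_\omega\overline{\gamma_{\omega,w}}\zeta_\omega-K^{-2}\xi_w\|^2\le\ell/|\Omega|$, and $\avg_\omega\|\sum_w\gamma_{\omega,w}w\|_2\le\ell$ in the group algebra of the free group.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $p=4\ell^7$. Split $Vx$ into homogeneous parts and expand $\tau_n((x^*x)^{p/2})$ in skeletons with $p$ geodesic sides. Let $b$ be the number of bases of level $n$. If $b\ge p\ell^7$ then $C_n^pK^{-\eps b/2}\le1$, so these skeletons contribute at most $(\ell^C\|x\|_2)^p$ by Proposition \ref{links} and Lemma \ref{count}.

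To the other skeletons we apply Proposition \ref{links} for $n-1$. This gives closed networks in which the boundary sides are deterministic vectors (if $b=0$ we just use \eqref{CS}). No cone of level $n$ has an open corner. So all stars are summed and admissible, and $b\le C(a+g)$ by Lemma \ref{bad}(2). By Lemmas \ref{gauss} and \ref{count}, their sum has $L^2$-norm at most $(\ell^C\|x\|_2)^p$. It exceeds $2^p$ times this bound with probability at most $4^{-p}$. Finally, apply \eqref{RD} to $(x^*x)^{p/4}$ and take the root of order $p/2$.

(2) Let $p=1000$ and expand $(\Tr\otimes\tau_n)(Z^*Z)^p$, with $2p$ loose letters on the boundary. Call such a letter simple if its cone has one open corner and one sector. Deleting that cone and its spokes leaves a geodesic side carrying $\beta^{1/2}K^\eps\zeta_\omega$ or its adjoint, and Lemma \ref{glue} allows us to reverse this. By Proposition \ref{wick} and inclusion--exclusion, using $\nu_\omega$ in place of $e_\omega$ removes exactly the diagrams having a simple letter. Skeletons with $b\ge\ell^7$ contribute at most $1$, by Proposition \ref{links} and Lemma \ref{count}.

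For the others, apply Proposition \ref{links} for $n-1$ and repeat the proof of Lemma \ref{gauss}. Because of the factor $\beta^{1/2}$ in $Z$, every cone of level $n$ is now summed with weight $\beta$. A cone with $s$ open corners has $s$ extra Gaussian factors $\gamma$, which occur in a cyclic trace. A pair formed by a $\gamma$ and a base is a vector of norm at most $CK^{-1}$, apart from the cost of cutting. A pair of two $\gamma$'s is the expectation over a fresh Gaussian matrix used twice, whose operator norm is $O(K^{-1/2})$ in all fixed moments. We treat these matrices as links. If the cycle contains fewer than two pairs of the first kind, the trace costs a further factor $K$.

In each of the two copies of the network, the label sums are therefore compensated as follows.
\begin{itemize}
\item A cone with $s\ge2$ contributes at most $K^{1.01-s/2}\le K^{0.01}$. There are at most $p$ of these.
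\item A cone with $s=1$ has an odd number of bases, hence at least three. If it is paired within itself, it contributes at most $K^{1.01-1-0.39}$ by Lemma \ref{fold}. Otherwise it contributes at most $K^{-0.04}$.
\item Each of the $a$ cones with $s=0$ contributes at most $K^{-0.04}$.
\end{itemize}
So the two bounds of Lemma \ref{gauss} become $K^{1+0.01p-0.04a}$ and $K^{1+1.01(a+2p)-0.0004g}$. Their weighted geometric mean is at most $K^{1+0.011p-c(a+g)}$. By Lemma \ref{bad}(2) we have $b\le C(a+g+p)$. Restoring the factor $(\ell^CK^\eps)^b$ thus gives at most $K^{1+0.012p}K^{-\eps b}$ if $\eps$ is small. Lemma \ref{count} and Markov's inequality bound the moment by $\ell^CK^{13}\le K^{14}$.

(3) The expectations of the two quantities are at most $C/|\Omega|$ and $1$.
\end{proof}

For $w\in\cS^m$ let $R_w$ be the image under $W$ of the part of $VX_w$ of length less than $\ell-m$. We call these elements \emph{remainders}, and include them in the set in (1). We also include $(z^*z)^{\lfloor\sqrt\ell\rfloor}$ for each of the finitely many letters and remainders $z$ of earlier levels. For large $r$ this gives
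\begin{equation}\label{norms}
\|R_w\|_{(n)}\le\ell^C\|X_w\|_2,\qquad \|z\|_{(n)}\le(1+2^{-n})\|z\|_{(n-1)}.
\end{equation}
This completes the inductive step.

\section{The factor and its subalgebras}

\subsection*{Spectral gap}
On each polynomial $\tau_n$ is eventually equal to $\tau$. So $\tau$ is a tracial state satisfying \eqref{gram}. As the lengths grow rapidly, Proposition \ref{further}(2) also holds for $\tau$. By \eqref{RD} and \eqref{norms} every letter is bounded in the GNS representation. Let $\bM$ be the von Neumann algebra generated by the plain letters. Then $W$ identifies $L^2(\bM)$ with the orthogonal sum of the plain parts of the spaces $(H_j,G_j)$. In particular $\bM$ is infinite dimensional and has separable predual.

\begin{proof}[Proof of Theorem A(1)]
Let $L_i\eta=s_i\eta$ and $L_i'\eta=\eta s_i$ be the concatenation operators. Multiplication by $s_i$ is self-adjoint, changes parity, and raises length by at most one. So the commutator with $s_i$ acts as $(L_i-L_i')+(L_i-L_i')^*$. Let $\partial_i$ delete an initial $s_i$ and annihilate other words. By \eqref{gram}, the rows $(L_i)$ and $(L_i')$ and the column $(\partial_i)$ have norm at most $\sqrt2$. For $\eta\perp1$ we have $\partial_i(L_i-L_i')\eta=\eta-L_i'\partial_i\eta$. Therefore
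\[\Big(\sum_i\|[s_i,W\eta]\|_2^2\Big)^{1/2}\ge\Big(\frac{10-2}{\sqrt2}-2\sqrt2\Big)\|\eta\|\ge\|\eta\| .\]
It follows that $\bM$ is a II$_1$ factor without property $\Gamma$.
\end{proof}

\subsection*{Absence of free subfactors}

\begin{lem}\label{L1}
For $\omega\in\Omega_n$ we have $\|e_\omega\|_1\le\beta_n^{1/2}$.
\end{lem}
\begin{proof}
Let $a,b$ be plain and $x,x'\in\{u,v\}$. In a diagram for $a^*[x,\omega,o][o,\omega,x']b$, the two $o$-spokes must be the two sides of one pendant edge. Deleting it gives
\[\tau(a^*[x,\omega,x']b)=\beta_n^{1/2}\,\tau\big(a^*[x,\omega,o][o,\omega,x']b\big).\]
So the matrix $([x,\omega,x'])_{x,x'\in\{u,v\}}$ is positive in $M_2(\bM)$. Its diagonal entries have trace $\beta_n^{1/2}$, since their only diagram is a single spoke. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

Suppose from now on that $\bM$ contains $L(\F_2)$ unitally. Then it contains the factor of the free group generated by $\cS$. Write $y_w$ for the unitary corresponding to a word $w$ in $\cS$.

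\begin{lem}\label{rank}
Suppose that $(\eta_w)_{w\in\cS^t}$ spans a subspace of $L^2(\bM)$ of dimension at most $|\cS|^{0.999t}$, and that $\avg_w\|\eta_w\|_2^2\le1$. Then $|\avg_w\langle\eta_w,y_w\rangle|\le(2|\cS|^{-0.00025})^t$.
\end{lem}
\begin{proof}
The proportion of words with at least $t/2000$ cancellations is at most $2^t|\cS|^{-0.0005t}$. A group element arising with fewer cancellations is represented by a proportion at most $2^t|\cS|^{-0.9995t}$ of all words. Distinct group elements are orthonormal. So the projection $P$ onto the subspace satisfies $\avg_w\|Py_w\|_2^2\le2^{t+1}|\cS|^{-0.0005t}$.
\end{proof}

\begin{lem}\label{seed}
There is a seed such that, at all sufficiently high levels treating it,
\[|\avg_w\langle W\xi_w,y_w\rangle|\ge K^{-\eps/2}.\]
\end{lem}
\begin{proof}
Let $\phi(t,j)$ be the supremum of $|\avg_a\langle X_a,y_a\rangle|$ over the families $(X_a)_{a\in\cS^t}$ of plain polynomials in $H_{\le j}$ which have a common parity and satisfy $\|X_a\|\le1$. Parity defines an automorphism of $\bM$. By Kaplansky's theorem and passage to even or odd parts, $\phi(1,j_0)\ge1/e$ for some $j_0\geq1$. Put $\alpha=1/j_0$ and
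\[\Psi=\sup_{t,j}\frac{\log\phi(t,j)-\alpha j}{t}\in[-2,0].\]
Choose such a family $(X_a)_{a\in\cS^{m_0}}$ in $H_{\le j}$, with coefficients in $\mathbb Q(i)$, whose correlation is at least $\exp(m_0(\Psi-\alpha/2)+\alpha j)$.

Define $T\eta=\avg_aX_a\eta y_a^*$ on $L^2(\bM)$. For even $r$, with $m=rm_0$ and $\ell=rj$, Jensen's inequality gives
\begin{equation}\label{jensen}
\avg_{w\in\cS^m}\langle X_w,y_w\rangle=\langle(TT^*)^{r/2}1,1\rangle\ge|\langle T1,1\rangle|^r\ge e^{m\Psi+\alpha\ell-\alpha m/2}\ge e^{-3m}.
\end{equation}
The $X_w$ lie in a space of dimension at most $2\cdot200^\ell$. By Lemma \ref{rank} this exceeds $|\cS|^{0.999m}$ for every even $r$. Hence $|\cS|^{m_0}\le200^{1.01j}$, and our family is a seed.

Consider a level treating it. The $X_w$ are contractions, so the seed was not replaced by zero, and $\|R_w\|\le3\ell^C$ by \eqref{norms}. The definition of $\Psi$ gives
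\[|\avg_w\langle R_w,y_w\rangle|\le3\ell^C\phi(m,\ell-m)\le3\ell^Ce^{m\Psi+\alpha\ell-\alpha m}.\]
For large $r$ this is at most half of the left side of \eqref{jensen}. So the family $X_w-R_w$ has correlation at least $\frac12e^{-3m}$ with $y_w$.

By Lemma \ref{concat}, $e^{-Cm}(X_w-R_w)$ is given by the formula for $W\xi_w$ with the projections $\Pi_i^\sigma$ omitted. Insert these projections one at a time. In the $i$th error term, fix $\sigma$ and all the $w_{i'}$ with $i'\ne i$, and move their unitaries to the other side of the inner product. The resulting vectors, indexed by $w_i$, span a space of dimension at most $k^{0.999}$. By Lemma \ref{rank} the total error is at most $C(2|\cS|^{-0.00025})^{m/q}$. If the constant $|\cS|$ is large enough, the correlation of $W\xi_w$ is therefore at least $\frac14e^{-(C+3)m}\ge K^{-\eps/2}$.
\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Take a level as in Lemma \ref{seed}, and put
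\[z_\omega=\sum_w\gamma_{\omega,w}y_w,\qquad I=\avg_\omega\langle\beta^{-1/2}e_\omega,z_\omega\rangle .\]
Haagerup's inequality \cite{Ha} gives $\|z_\omega\|\le(m+1)^2\|z_\omega\|_2$. Hence $|I|\le\ell^3$, by Lemma \ref{L1} and Proposition \ref{further}(3).

On the other hand, let $Y=(y_ay_b)_{a,b\in\cS^{m/2}}$. By the definitions of $\nu_\omega$ and $Z$,
\[I=K^\eps\avg_\omega\langle W\zeta_\omega,z_\omega\rangle+K^{-1.01}(\Tr\otimes\tau)(Y^*Z).\]
By Proposition \ref{further}(3), the average here differs from $\avg_w\langle W\xi_w,y_w\rangle$ by at most $K(\ell/|\Omega|)^{1/2}\le K^{-0.04}$. The matrix $Y$ is a column of $K$ unitaries times a row of $K$ unitaries. So it is $K$ times a partial isometry whose support has trace one. By H\"older's inequality and Proposition \ref{further}(2), the last term has modulus at most $K^{-1.01}\cdot K\cdot K^{0.007}\le1$. Thus
\[\ell^3\ge|I|\ge K^{\eps/2}-2,\]
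which contradicts \eqref{sizes}. So $\bM$ contains no unital copy of $L(\F_2)$.

If an amplification of $\bM$ contained $L(\F_2)$, it would contain $L(\F_\infty)$. This factor is isomorphic to all its amplifications \cite{Ra}, so it would embed unitally into $\bM$.
\end{proof}

In particular, the device of enlarging a Haagerup subalgebra by a free element is never available for diffuse subalgebras of $\bM$.

\begin{cor}
No diffuse von Neumann subalgebra of $\bM$ is freely independent from a subalgebra other than $\mathbb C1$.
\end{cor}
\begin{proof}
A Haar unitary and a non-trivial projection which are free generate an interpolated free group factor \cite{Dy}, that is, an amplification of $L(\F_2)$.
\end{proof}

\section{Open problems}

\begin{prob}
Does every II$_1$ factor with Property (T) contain $L(\F_2)$?
\end{prob}

This is the remaining question of Popa. Our construction starts from free semicircular elements, and one would like to start from a hyperbolic Kazhdan group instead.

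\begin{prob}
Find a non-amenable II$_1$ factor all of whose Haagerup subalgebras are amenable.
\end{prob}

In such a factor the maximal Haagerup subalgebras of \cite{JS} would be exactly the maximal amenable ones. Freeness enters our proof only through Lemma \ref{rank} and the bound on $\|z_\omega\|$, but we do not know a substitute for these in a general Haagerup subalgebra.

\begin{prob}
Can the factor in Theorem A be chosen to be a group factor, or Connes embeddable?
\end{prob}

\end{document}
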